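\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{{\mathbf A}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\me}{\widetilde{\alpha}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title[Minimal exponents and multiplicities]{The minimal exponent and the multiplicity of a local complete intersection}
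\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen, Dirks, and Musta\c{t}\u{a} gave a formula for the minimal exponent of the cone over a transverse complete intersection. We show that it is an upper bound at every singular point of every local complete intersection, once the degrees of the equations are replaced by quotients of mixed multiplicities. This gives optimal bounds for the multiplicity of higher Du Bois and higher rational complete intersection singularities; for rational singularities, the bound was conjectured by Watanabe. The proof combines a general upper bound for the minimal exponent in terms of divisorial valuations with an inequality for the conductor of a complete intersection curve.
\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper, $X$ is a smooth, irreducible complex algebraic variety of dimension $n$ and $P\in X$ is a point, with maximal ideal $\fm_P\subseteq\cO_{X,P}$. The local Bernstein-Sato polynomial of a nonzero $f\in\fm_P$ is the monic generator $b_{f,P}(s)$ of the ideal of those $b(s)\in\CC[s]$ for which
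$$b(s)f^s\in\cD_{X,P}[s]\cdot f^{s+1}.$$
It is divisible by $s+1$ and its roots are negative rational numbers. Following Saito \cite{Sai}, the \emph{minimal exponent} $\me_P(f)$ is the smallest $\alpha$ such that $-\alpha$ is a root of $b_{f,P}(s)/(s+1)$; it is infinite if there is no such root.

Chen, Dirks, Musta\c{t}\u{a}, and Olano \cite{CDMO} extended this invariant to closed subschemes $Z\subseteq X$ that are local complete intersections, of pure codimension $r\geq 1$. If $f_1,\ldots,f_r$ generate the ideal $\cI_Z$ at $P$, then it follows from their main theorem that
\begin{equation}\label{eq_Cayley}
\me_P(Z)=\min_{y\in\A^r\smallsetminus\{0\}}\me_{(P,y)}(y_1f_1+\ldots+y_rf_r).
\end{equation}
They also showed that the log canonical threshold is given by
\begin{equation}\label{eq_lct}
\lct_P(X,Z)=\min\big\{\me_P(Z),r\big\}.
\end{equation}
The values larger than $r$ measure how mild the singularity is from the point of view of Hodge theory. For an integer $k\geq 0$, the scheme $Z$ is $k$-Du Bois at $P$ exactly when $\me_P(Z)\geq r+k$ (see \cite{MP2} and \cite{CDMO}), and it is $k$-rational at $P$ exactly when $\me_P(Z)>r+k$ (see \cite{CDM2}). For $k=0$ these are the usual Du Bois and rational singularities.

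A basic property in codimension one is that a large minimal exponent forces a small multiplicity. By \cite[Theorem~E]{MP1}, at a singular point of a hypersurface we have
\begin{equation}\label{eq_hyp}
\me_P(f)\leq \frac{n}{\mult_P(f)},
\end{equation}
and cones over smooth projective hypersurfaces give equality. In higher codimension, the corresponding cones were treated by Chen, Dirks, and Musta\c{t}\u{a} in \cite{CDM1}. They proved that if $Z\subseteq\A^n$ is the cone over a transverse intersection of smooth hypersurfaces of degrees $2\leq d_1\leq\ldots\leq d_r$, then
\begin{equation}\label{eq_cone}
\me_0(Z)=\min_{1\leq i\leq r}\Big\{i+\frac{n-d_1-\ldots-d_i}{d_i}\Big\}.
\end{equation}
They also obtained an upper bound of the same shape for equations that need not be homogeneous, in which the $d_i$ are the (weighted) orders of the equations. Formulas for semi-quasihomogeneous and for Khovanskii nondegenerate complete intersections were given later by Lee \cite{Lee}.

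When $r\geq 2$, however, the orders of the equations do not bound the multiplicity, because the initial forms need not be a regular sequence. For instance, if $G_1$ and $G_2$ are general forms of degree $N\geq 3$, then $x_1x_2+G_1$ and $x_1x_3+G_2$ have order $2$, but they define a singularity of multiplicity $N+2$. This difficulty is already present for rational singularities. Watanabe \cite{Wat} conjectured that a rational complete intersection singularity of dimension $m$ has multiplicity at most $2^{m-1}$. The best earlier result we know of is due to Shibata \cite{Shi}, who proved the conjecture for $m\leq 32$; for bounds by binomial coefficients, valid for all rational singularities, see \cite{Hel} and \cite{HW}.

Our main result says that (\ref{eq_cone}) becomes a universal upper bound if the degrees are read off from multiplicities. For $1\leq i\leq r$, let $e_i$ be the multiplicity at $P$ of the subscheme defined by $i$ general linear combinations of $f_1,\ldots,f_r$, and put $e_0=1$. We define the \emph{local degrees} of $Z$ at $P$ to be the rational numbers
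$$d_i=e_i/e_{i-1}\quad\text{for}\quad 1\leq i\leq r.$$
They satisfy $1\leq d_1\leq\ldots\leq d_r$ and $d_1\cdots d_r=\mult_P(Z)$ (see Section~\ref{sec_main}). For a cone over a projective complete intersection, they are the degrees of the equations.

\begin{thm}\label{thm_main}
Let $Z$ be a local complete intersection in $X$, of pure codimension $r$. If $P$ is a singular point of $Z$, with local degrees $d_1,\ldots,d_r$, then
$$\me_P(Z)\leq\min_{1\leq i\leq r}\Big\{i+\frac{n-d_1-\ldots-d_i}{d_i}\Big\}.$$
\end{thm}

There is no hypothesis on the tangent cone or on the singular locus. By (\ref{eq_cone}), the bound is attained for all integers $2\leq d_1\leq\ldots\leq d_r$. The cones in \cite{CDM1} thus have the largest minimal exponent among all singularities with the same local degrees. In the range that matters for Hodge theory, we obtain the extension of (\ref{eq_hyp}) to arbitrary codimension, as well as bounds that depend only on $\dim(Z)$.

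\begin{thm}\label{thm_mult}
In the setting of Theorem~\ref{thm_main}, put $m=\dim(Z)=n-r$ and let $k\geq 0$ be an integer.
\begin{enumerate}
\item[i)] If $Z$ is Du Bois at $P$, then
$$\me_P(Z)\leq\frac{n}{\mult_P(Z)^{1/r}}.$$
If equality holds, then the tangent cone of $Z$ at $P$ is defined by a regular sequence of $r$ forms of the same degree.
\item[ii)] If $Z$ is $k$-Du Bois at $P$, then
$$d_1+\ldots+d_r+kd_r\leq n\quad\text{and}\quad\mult_P(Z)\leq 2^{m-2k}.$$
\item[iii)] If $Z$ is $k$-rational at $P$, then
$$d_1+\ldots+d_r+kd_r\leq n-1\quad\text{and}\quad\mult_P(Z)\leq 2^{m-2k-1}.$$
\end{enumerate}
If the multiplicity is equal to the bound in ii) or iii), then the tangent cone is a complete intersection of quadrics in $T_PZ$.
\end{thm}

The case $k=0$ of iii) is Watanabe's conjecture. All these bounds are optimal: by (\ref{eq_cone}), the $m$-dimensional cone over a general intersection of $r$ quadrics, which has multiplicity $2^r$, is $k$-Du Bois when $r\leq m-2k$ and $k$-rational when $r\leq m-2k-1$.

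The proofs rest on two results that may be useful elsewhere. The first one deals with the fact that an arbitrary divisor over $X$ gives an upper bound for the log canonical threshold, but not for the minimal exponent. Let $E$ be a prime divisor on a smooth variety $\widetilde{X}$, with a proper birational morphism $\widetilde{X}\to X$ that maps $E$ to $P$. We write $k_E$ for the coefficient of $E$ in $K_{\widetilde{X}/X}$ and put $a_E=\ord_E(\cI_Z)$. If $z$ is an equation of $E$ at its generic point and $\varphi\in\cO_{X,P}$ has $\ord_E(\varphi)=w$, then the \emph{initial form} of $\varphi$ along $E$ is
$$\ini_E(\varphi)=(\varphi/z^w)\vert_E\cdot\tau^w\in\CC(E)[\tau],$$
where $\tau$ is a variable. The algebraic independence of a set of initial forms does not depend on the choice of $z$.

\begin{thm}\label{thm_val}
Let $Z$ be a local complete intersection in $X$, of pure codimension $r$, and let $E$ be a divisor as above, with center $P\in Z$. Suppose that there are $\varphi_1,\ldots,\varphi_n\in\fm_P$, whose initial forms along $E$ are algebraically independent over $\CC$, and an integer $p$, with $0\leq p\leq r-1$, such that
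\begin{enumerate}
\item[a)] $\varphi_i\in\cI_Z$ and $\ord_E(\varphi_i)=a_E$ for $i\leq p$, and
\item[b)] $\ord_E(\varphi_i)<a_E$ for $i>p$.
\end{enumerate}
Then we have
$$\me_P(Z)\leq\frac{k_E+1}{a_E}.$$
\end{thm}

This is a counterpart to \cite[Theorem~1.3]{CDM1}, where the minimal exponent is bounded below by the least of the quotients $(k_E+1)/a_E$ on a strong factorizing resolution. For a hypersurface, the hypothesis asks for $n$ functions with independent initial forms that vanish along $E$ less than the equation does; a weighted blow-up with weights smaller than $a_E$ gives back the inequality in \cite[Proposition~2.1]{CDM1}. One cannot allow $p=r$, as the blow-up of a point on a smooth $Z$ shows. We do not claim that the minimal exponent is always computed by a divisor as in the theorem. Related questions about upper bounds for minimal exponents are raised in \cite{Mus}.

To prove Theorem~\ref{thm_val}, we realize a given function as the restriction of a function in more variables, for which a root of the Bernstein-Sato polynomial can be exhibited directly. The idea of detecting such roots by residues along a divisor is classical (see, for example, \cite{Loe}). The role of the extra variables is to guarantee that the residue does not vanish.

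The second result controls the discrepancies of the divisors to which Theorem~\ref{thm_val} is applied. For a reduced curve $C$, we denote by $\delta_P(C)$ the colength of $\cO_{C,P}$ in its normalization.

\begin{thm}\label{thm_curve}
If $C$ is a reduced local complete intersection curve in $X$, with local degrees $d_1,\ldots,d_{n-1}$ at $P\in C$, then
$$2\delta_P(C)\geq \mult_P(C)\cdot\sum_{j=1}^{n-1}(d_j-1).$$
\end{thm}

Its proof borrows the reduction to counting monomials from the work of de Fernex, Ein, and Musta\c{t}\u{a} \cite{dFEM}, and the use of quotients of mixed multiplicities from that of Demailly and Ph\d{a}m \cite{DP}. Those papers give lower bounds for log canonical thresholds, using monomials in local coordinates. We use monomials in the equations of $C$, and this leads to bounds in the opposite direction.

\section{An upper bound via divisorial valuations}\label{sec_val}

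This section is devoted to the proof of Theorem~\ref{thm_val}. Besides (\ref{eq_Cayley}) and the invariance of the minimal exponent under smooth pull-back, we only need the restriction theorem \cite[Theorem~E(1)]{MP1}: if $X$ is a smooth subvariety of a smooth variety $Y$, and $G\in\cO_{Y,P}$ vanishes at $P$ but not identically on $X$, then
\begin{equation}\label{eq_restr}
\me_P(G\vert_X)\leq\me_P(G).
\end{equation}

We start with two lemmas that produce roots of Bernstein-Sato polynomials. Consider variables $\xi=(\xi_1,\ldots,\xi_n)$ and $\zeta=(\zeta_1,\ldots,\zeta_n)$, and put
$$Q=1+\xi_1\zeta_1+\ldots+\xi_n\zeta_n\quad\text{and}\quad S=\CC[\xi,\zeta,Q^{-1}].$$

\begin{lem}\label{lem_functional}
For every $\sigma\in\CC\smallsetminus\ZZ$, there is a linear map $L\colon S\cdot Q^{\sigma}\to\CC$ that vanishes on the images of all $\partial_{\xi_i}$ and $\partial_{\zeta_i}$, and such that $L(Q^{\sigma})\neq 0$.
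\end{lem}

\begin{proof}
After a linear change of variables, we may write $Q=1-u_1^2-\ldots-u_{2n}^2$. For $h\in\CC[u]$ and ${\rm Re}(s)\gg 0$, let $I(h,s)$ be the integral of $hQ^s$ over the unit ball in $\RR^{2n}$. In polar coordinates, we see that this is a linear combination of the functions $\big((s+1)\cdots(s+n+j)\big)^{-1}$, with $j\geq 0$. It is therefore a rational function of $s$, with no poles outside $\ZZ$. The identities
$$I(hQ,s)=I(h,s+1)\quad\text{and}\quad I(\partial_{u_i}h,s)+s\cdot I(h\,\partial_{u_i}Q,s-1)=0$$
hold for ${\rm Re}(s)\gg 0$, the second one by Stokes' theorem, hence they hold for all $s\notin\ZZ$. By the first one, $L(hQ^{\sigma-j})=I(h,\sigma-j)$ is well defined, and by the second one, $L$ vanishes on derivatives. Finally, $L(Q^{\sigma})=\pi^n\big((\sigma+1)\cdots(\sigma+n)\big)^{-1}\neq 0$.
\end{proof}

In what follows, $O(t)$ stands for an element of $t\cdot\CC[\xi,\zeta][[t]]$.

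\begin{lem}\label{lem_root}
Let $Y$ be a smooth variety of dimension $2n+1$, let $P\in Y$ and $G\in\cO_{Y,P}$, and let $\omega$ be a generator of $\omega_{Y,P}$. Suppose that there is a $\CC$-algebra homomorphism $\Psi\colon\cO_{Y,P}\to\CC[\xi,\zeta][[t]]$ such that
$$\Psi(G)=t^M\big(Q+O(t)\big)\quad\text{and}\quad\Psi(\omega)=t^B\big(c+O(t)\big)\frac{dt}{t}\wedge d\xi\wedge d\zeta,$$
where $c\in\CC^*$, and $M$ and $B$ are positive integers with $B/M\notin\ZZ$. Then $\me_P(G)\leq B/M$.
\end{lem}

\begin{proof}
Put $\sigma=-B/M$ and $b=b_{G,P}$. Since $\sigma\neq -1$, it is enough to show that $b(\sigma)=0$. By specializing the functional equation at $s=\sigma$, we get $D\in\cD_{Y,P}$ such that $b(\sigma)G^{\sigma}=D\cdot G^{\sigma+1}$ in $\cO_{Y,P}[G^{-1}]G^{\sigma}$. Integration by parts then gives $h\in\cO_{Y,P}$ and a form $\beta\in\Omega^{2n}_{Y,P}[G^{-1}]G^{\sigma}$ such that
\begin{equation}\label{eq_exact}
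b(\sigma)G^{\sigma}\omega-hG^{\sigma+1}\omega=d\beta.
\end{equation}

Write $\Psi(G)=t^MQ(1+\epsilon)$, with $\epsilon\in tS[[t]]$. We extend $\Psi$ to a map from $\cO_{Y,P}[G^{-1}]G^{\sigma}$ to $S((t))Q^{\sigma}$ by sending $G^{\sigma}$ to $t^{-B}Q^{\sigma}(1+\epsilon)^{\sigma}$, the last factor being given by the binomial series. The induced map on differential forms commutes with $d$.

Given a top degree form with coefficients in $S((t))Q^{\sigma}$, we take its coefficient of $t^0\,\frac{dt}{t}\wedge d\xi\wedge d\zeta$ and apply to it the map $L$ in Lemma~\ref{lem_functional}. This operation kills exact forms, since the image of $t\partial_t$ has no constant term and $L$ vanishes on the derivatives with respect to $\xi$ and $\zeta$. It also kills the image of $hG^{\sigma+1}\omega$, whose coefficient lies in $t^MS[[t]]Q^{\sigma}$. It takes the value $c\cdot L(Q^{\sigma})\neq 0$ on the image of $G^{\sigma}\omega$. We conclude from (\ref{eq_exact}) that $b(\sigma)=0$.
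\end{proof}

The next proposition contains the main construction. We denote by $x_1,\ldots,x_n$ a regular system of parameters of $\cO_{X,P}$.

\begin{prop}\label{prop_box}
Let $f\in\fm_P$ be nonzero and let $\Phi\colon\cO_{X,P}\to\CC[[t,\xi_1,\ldots,\xi_n]]$ be a local homomorphism of $\CC$-algebras. Suppose that $A$ and $N$ are positive integers for which the following conditions hold:
\begin{enumerate}
\item[i)] The determinant of $\big(\partial\Phi(x_i)/\partial\xi_j\big)_{i,j}$ is $t^A$ times a unit.
\item[ii)] For $1\leq i\leq n$, there are $\varphi_i\in\fm_P$, $\rho_i\in\CC[t]$, and an integer $w_i$, with $0\leq w_i<N$, such that $\Phi(\varphi_i)=\rho_i(t)+t^{w_i}\xi_i$.
\item[iii)] There is $\rho\in\CC[t]$ such that $\Phi(f)-\rho(t)$ is divisible by $t^N$.
\end{enumerate}
Then $\me_P(f)\leq A/N$.
\end{prop}

\begin{proof}
After adding to $\rho$ a constant multiple of $t^N$, we may assume that $\Phi(f)-\rho(t)$ lies in $t^N\cdot(t,\xi_1,\ldots,\xi_n)$. Since $\Phi$ is local, we have $\rho(0)=0$. Fix an integer $\ell\geq 3$ and put
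$$m_i=\ell(N-w_i)-2\geq 1\quad\text{for}\quad 1\leq i\leq n.$$
Let $Y=X\times\A^{n+1}$, with coordinates $y_0,\ldots,y_n$ on the second factor, and identify $X$ with $X\times\{0\}$. The function
$$G=f-\rho(y_0^{\ell})+y_0^{\ell N}+\sum_{i=1}^n\big(\varphi_i-\rho_i(y_0^{\ell})\big)\cdot(y_i^{m_i}-y_0^{m_i})$$
restricts to $f$ on $X$, hence $\me_P(f)\leq\me_P(G)$ by (\ref{eq_restr}).

We define $\Psi\colon\cO_{Y,P}\to\CC[\xi,\zeta][[t]]$ as follows. On $\cO_{X,P}$, it is given by $\Phi$ followed by the substitution $t\mapsto t^{\ell}$, $\xi_i\mapsto t\xi_i$. On the new coordinates, it is given by
$$\Psi(y_0)=t\quad\text{and}\quad\Psi(y_i)=t(1+t\zeta_i)^{1/m_i}\quad\text{for}\quad 1\leq i\leq n.$$
Functions that vanish at $P$ are mapped to multiples of $t$, so $\Psi$ is indeed defined on the local ring. We have
$$\Psi\big(\varphi_i-\rho_i(y_0^{\ell})\big)=t^{\ell w_i+1}\xi_i\quad\text{and}\quad\Psi(y_i^{m_i}-y_0^{m_i})=t^{m_i+1}\zeta_i,$$
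while $\Psi\big(f-\rho(y_0^{\ell})\big)$ is divisible by $t^{\ell N+1}$. It follows that
$$\Psi(G)=t^{\ell N}\big(Q+O(t)\big).$$

Consider next $\omega=dy_0\wedge dx_1\wedge\ldots\wedge dx_n\wedge dy_1\wedge\ldots\wedge dy_n$. By i), the determinant of $\big(\partial\Psi(x_i)/\partial\xi_j\big)$ has the form $t^{\ell A+n}\big(c'+O(t)\big)$, with $c'\in\CC^*$. Since $\partial\Psi(y_i)/\partial\zeta_i=t^2\big(\frac{1}{m_i}+O(t)\big)$, we get
$$\Psi(\omega)=t^{\ell A+3n+1}\big(c+O(t)\big)\frac{dt}{t}\wedge d\xi\wedge d\zeta,\quad\text{with}\quad c\in\CC^*.$$
For $\ell\gg 0$, the number $\frac{A}{N}+\frac{3n+1}{\ell N}$ is not an integer, and Lemma~\ref{lem_root} gives
$$\me_P(f)\leq\me_P(G)\leq\frac{A}{N}+\frac{3n+1}{\ell N}.$$
The assertion follows by letting $\ell$ go to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_val}]
Put $a=a_E$ and $w_i=\ord_E(\varphi_i)$. By hypothesis, the initial forms of the $\varphi_i$ define a dominant rational map $E\times\CC^*\dashrightarrow\A^n$. This map is \'{e}tale at a general point $(q,\tau_0)$. We may assume that the equation $z$ of $E$ is part of a regular system of parameters $z,z_2,\ldots,z_n$ of $\cO_{\widetilde{X},q}$ and that $K_{\widetilde{X}/X}=k_EE$ around $q$. Consider the composition
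$$\Phi\colon\cO_{X,P}\to\widehat{\cO}_{\widetilde{X},q}=\CC[[z,z_2,\ldots,z_n]]\to\CC[[t,z_1,z_2,\ldots,z_n]],$$
where the second map sends $z$ to $t(\tau_0+z_1)$. For every $h$, the series $\Phi(h)$ is divisible by $t^{\ord_E(h)}$, and modulo $t$ the quotient is the Taylor expansion of $\ini_E(h)$ at $(q,\tau_0)$. We can thus write
$$\Phi(\varphi_i)=t^{w_i}(c_i+\xi_i),\quad\text{with}\quad c_i\in\CC,$$
in such a way that $t,\xi_1,\ldots,\xi_n$ is a regular system of parameters. We use it to identify the target of $\Phi$ with $\CC[[t,\xi]]$. The determinant of $\big(\partial\Phi(x_i)/\partial z_j\big)$ is $t^{k_E+1}$ times a unit, hence so is that of $\big(\partial\Phi(x_i)/\partial\xi_j\big)$.

Every nontrivial $\CC$-linear combination of $\varphi_1,\ldots,\varphi_p$ has order $a$ along $E$, while the elements of $\fm_P\cdot\cI_Z$ have order $>a$. We can therefore find generators $f_1,\ldots,f_r$ of $\cI_Z$ at $P$ with $f_j=\varphi_j$ for $j\leq p$. Write $\Phi(f_r)=t^aH$. Since $p<r$, after subtracting from $f_r$ a linear combination of $f_1,\ldots,f_p$, we may assume that
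\begin{equation}\label{eq_H}
\frac{\partial H}{\partial\xi_j}(0)=0\quad\text{for}\quad 1\leq j\leq p.
\end{equation}
Let $h=f_r+y_1f_1+\ldots+y_{r-1}f_{r-1}$, a function on $X\times\A^{r-1}$ defined around $(P,0)$. On the locus where $y_r\neq 0$, the hypersurface in (\ref{eq_Cayley}) is a smooth pull-back of the one defined by $h$, hence
$$\me_P(Z)\leq\me_{(P,0)}(h).$$

Given $\ell\geq 2$, we define $\Phi_{\ell}\colon\cO_{X\times\A^{r-1},(P,0)}\to\CC[[t,\xi_1,\ldots,\xi_{n+r-1}]]$ by composing $\Phi$ with the substitution
$$t\mapsto t^{\ell},\qquad\xi_i\mapsto t\xi_i\quad\text{for}\quad i\leq p,\qquad\xi_i\mapsto t^2\xi_i\quad\text{for}\quad p<i\leq n,$$
and by putting $\Phi_{\ell}(y_j)=t^2\xi_{n+j}$. Let us check the conditions in Proposition~\ref{prop_box} for $h$, with $N=\ell a+2$.

Condition i) holds with $A=\ell(k_E+1)+2(n+r-1)-p$. For ii), we use the functions $\varphi_1,\ldots,\varphi_n,y_1,\ldots,y_{r-1}$. The corresponding exponents are $\ell a+1$ for $\varphi_i$ with $i\leq p$, then $\ell w_i+2$ for $\varphi_i$ with $i>p$, and $2$ for the $y_j$. All of them are less than $N$, since $w_i<a$ for $i>p$. Finally, it follows from (\ref{eq_H}) that $\Phi_{\ell}(f_r)-H(0)t^{\ell a}$ is divisible by $t^N$, and so is each $\Phi_{\ell}(y_jf_j)$. This gives iii). We conclude that
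$$\me_P(Z)\leq\frac{\ell(k_E+1)+2(n+r-1)-p}{\ell a+2}$$
for all $\ell\geq 2$, and we obtain the theorem by passing to the limit.
\end{proof}

\section{A lower bound for the conductor of a complete intersection curve}\label{sec_curve}

We now turn to Theorem~\ref{thm_curve}, which we prove in a slightly more flexible form. Let $V$ be a smooth variety of dimension $c+1\geq 2$, let $(R,\fm)$ be its local ring at a point $P$, and suppose that $g_1,\ldots,g_c\in\fm$ define a reduced curve $C$ around $P$. We fix a generator $\omega$ of $\omega_{V,P}$ and denote by $\eta$ the residue along $C$ of $\omega/(g_1\cdots g_c)$, which generates the dualizing sheaf of $C$ at $P$. For every point $q$ of the normalization of $C$ that lies over $P$, we put
$$b_q=\ord_q(\fm)\quad\text{and}\quad\gamma_q=-\ord_q(\eta).$$
We have $\sum_qb_q=\mult_P(C)$. Since $C$ is Gorenstein, the $\gamma_q$ are the exponents of the conductor and $\sum_q\gamma_q=2\delta_P(C)$ (see \cite[Chapter~IV]{Ser}).

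\begin{prop}\label{prop_curve}
For $0\leq j\leq c$, let $e_j$ be the multiplicity of $R/(g_1,\ldots,g_j)$, and for $j\geq 1$, let $d_j=e_j/e_{j-1}$. If $d_1\leq\ldots\leq d_c$, then
$$\sum_q\gamma_q\geq e_c\cdot\sum_{j=1}^c(d_j-1).$$
\end{prop}

Theorem~\ref{thm_curve} is the case when the $g_j$ are general linear combinations of generators of the ideal of $C$.

We order $\ZZ_{\geq 0}^c$ lexicographically, so that $u'>u$ if the first nonzero entry of $u'-u$ is positive. We write $g^u=g_1^{u_1}\cdots g_c^{u_c}$ and denote by $J_u$ the ideal generated by the $g^{u'}$, with $u'>u$. For an integer $\lambda\geq 0$, consider the ideal of leading coefficients
$$\fb(\lambda,u)=\{a\in R\mid ag^u\in\fm^{\lambda}+J_u\}.$$
It contains $g_1,\ldots,g_c$. Since the order is compatible with addition, we have
\begin{equation}\label{eq_product}
\fb(\lambda,u)\cdot\fb(\lambda',u')\subseteq\fb(\lambda+\lambda',u+u').
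\end{equation}

We will bound these ideals using the effectivity of the different (see \cite[Section~4.1]{Kol}), in the following form. Let $D$ be a prime divisor on a normal variety $W$, and let $\Omega$ be a nonzero rational $p$-canonical form on $W$, with $\dv(\Omega)\leq 0$ and with a pole of order exactly $p$ along $D$. Then the residue of $\Omega$, viewed as a rational $p$-canonical form on the normalization of $D$, again has divisor $\leq 0$. Indeed, this divisor is $-p$ times the different of the effective ${\mathbf Q}$-divisor $-\frac{1}{p}\dv(\Omega)-D$. No assumption on the singularities of $W$ is needed: one reduces to the case of a surface, where the inequality $\dv(\Omega)\leq 0$ persists on the minimal resolution by the negativity lemma, and then one applies the adjunction formula.

\begin{lem}\label{lem_diagonal}
If $p\geq 0$ and $a\in\fb\big(\lambda,(p,\ldots,p)\big)$, then for every $q$ we have
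$$\ord_q(a)\geq b_q\lambda-p(cb_q+\gamma_q).$$
\end{lem}

\begin{proof}
If $p=0$, then $a\in\fm^{\lambda}+(g_1,\ldots,g_c)$ and the assertion is clear. We assume that $p\geq 1$, and also that $a$ does not vanish identically on the irreducible component $C'$ of $C$ that corresponds to $q$. Choose $h\in\fm^{\lambda}$ congruent to $a(g_1\cdots g_c)^p$ modulo $J_{(p,\ldots,p)}$. This ideal is generated by the elements $g_1^p\cdots g_{j-1}^pg_j^{p+1}$, hence there are $h_j,v_j\in R$ such that
\begin{equation}\label{eq_nested}
h_0=h,\quad h_c=a,\quad\text{and}\quad h_{j-1}=g_j^p\,(h_j+g_jv_j)\quad\text{for}\quad 1\leq j\leq c.
\end{equation}
After shrinking $V$, we may assume that these functions are regular and that $\omega$ generates $\omega_V$.

Since $C$ is reduced, $g_1,\ldots,g_c$ is a regular system of parameters at the generic point of $C'$. For $0\leq j\leq c$, there is thus a unique irreducible component $Y_j$ of the zero locus of $g_1,\ldots,g_j$ that contains $C'$. It is smooth at the generic point of $C'$, where its canonical sheaf is generated by the residue $\eta_j$ of $\omega/(g_1\cdots g_j)$. It follows from (\ref{eq_nested}), by descending induction on $j$, that $h_j$ is nonzero on $Y_j$ and that $h_{j-1}\vert_{Y_{j-1}}$ vanishes to order exactly $p$ along $Y_j$.

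Let $x\in\fm$ be such that $\ord_q(x)=b_q$, and consider on $Y_j$ the rational $p$-canonical form
$$\Omega_j=\frac{x^{\lambda-pc}}{h_j}\cdot\eta_j^{\otimes p}.$$
By the previous paragraph, $\Omega_{j-1}$ has a pole of order exactly $p$ along $Y_j$, and its residue is $\pm\Omega_j$.

Let $W_0$ be the open subset of the blow-up of $V$ at $P$ on which $x$ generates the ideal of the exceptional divisor $F$. Since $K_{W_0/V}=cF$ and $h\in\fm^{\lambda}$, on $W_0$ we have
$$\dv(\Omega_0)=\lambda F-\dv(h)\leq 0.$$
For $j\geq 1$, let $W_j$ be the normalization of the strict transform of $Y_j$ in $W_{j-1}$. This makes sense, since $W_{j-1}\to Y_{j-1}$ is an isomorphism over the generic point of $C'$. By applying successively the effectivity of the different, we obtain $\dv(\Omega_j)\leq 0$ on $W_j$ for all $j$. The curve $W_c$ is the normalization of the strict transform of $C'$ in $W_0$, hence it contains $q$, by the choice of $x$. We conclude that
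$$0\geq\ord_q(\Omega_c)=b_q(\lambda-pc)-p\gamma_q-\ord_q(a),$$
which is the desired inequality.
\end{proof}

A convexity argument extends this bound to all exponents.

\begin{lem}\label{lem_linear}
For every $q$, there is $\beta_q=(\beta_{q,1},\ldots,\beta_{q,c})\in\RR_{\geq 1}^c$, with $\sum_j\beta_{q,j}=c+\gamma_q/b_q$, such that
$$\ord_q(a)\geq b_q\big(\lambda-\langle\beta_q,u\rangle\big)\quad\text{for all}\quad\lambda,\,u,\quad\text{and}\quad a\in\fb(\lambda,u).$$
\end{lem}

\begin{proof}
Put $\kappa=c+\gamma_q/b_q$. Let $\Sigma\subseteq\RR^c\times\RR$ be the set of all pairs $\big(u,\lambda-\ord_q(a)/b_q\big)$, where $a\in\fb(\lambda,u)$ has finite order at $q$. By (\ref{eq_product}), this set is closed under addition. It contains $(u,0)$ for every $u\in\ZZ_{\geq 0}^c$, since $\fb(0,u)=R$. By adding such an element, we can make all entries of $u$ equal to the largest one, hence Lemma~\ref{lem_diagonal} gives
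$$y\leq\kappa\cdot\max_ju_j\quad\text{for all}\quad (u,y)\in\Sigma.$$
Since $\Sigma$ is closed under addition, the same inequality holds for rational convex combinations of elements of $\Sigma$, and thus on the convex hull of $\Sigma$.

The right-hand side is the maximum of $\langle\beta,u\rangle$ over the simplex $\Delta=\{\beta\in\RR_{\geq 0}^c\mid\sum_j\beta_j=\kappa\}$. By the minimax theorem, for every finite subset of $\Sigma$ there is $\beta\in\Delta$ such that $y\leq\langle\beta,u\rangle$ for all $(u,y)$ in this subset. Since $\Delta$ is compact, there is $\beta_q\in\Delta$ that works for all of $\Sigma$. Finally, if $u$ is the $j$-th standard basis vector, then $1\in\fb(1,u)$, hence $\beta_{q,j}\geq 1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_curve}]
Fix $i$, with $0\leq i\leq c-1$. For $\lambda\geq 1$, let $U_{\lambda}$ be the set of those $u\in\ZZ_{\geq 0}^c$ with $u_1=\ldots=u_i=0$ and $\sum_ju_j<\lambda$. For $u\in U_{\lambda}$, the ideal $\fm^{\lambda}+J_u$ contains $g_1,\ldots,g_i$, and by definition
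$$\big(\fm^{\lambda}+J_u+(g^u)\big)/(\fm^{\lambda}+J_u)\simeq R/\fb(\lambda,u).$$
Since $J_{u'}+(g^{u'})\subseteq J_u$ whenever $u'>u$, these quotients are distinct steps in a single chain of ideals. Therefore
$$\dim_{\CC}R/\big(\fm^{\lambda}+(g_1,\ldots,g_i)\big)\geq\sum_{u\in U_{\lambda}}\dim_{\CC}R/\fb(\lambda,u).$$
Each $R/\fb(\lambda,u)$ is a quotient of $\cO_{C,P}$. By passing to the normalization and using Lemma~\ref{lem_linear}, we get
$$\dim_{\CC}R/\fb(\lambda,u)\geq-\delta_P(C)+\sum_qb_q\cdot\max\big\{\lambda-\langle\beta_q,u\rangle,0\big\}.$$

We sum these inequalities over $u$, divide by $\lambda^{c-i+1}/(c-i+1)!$, and let $\lambda$ go to infinity. The set $U_{\lambda}$ has at most $\lambda^{c-i}$ elements, so the terms $\delta_P(C)$ do not contribute. The other terms give Riemann sums; note that the condition $\sum_ju_j<\lambda$ removes no positive term, since all $\beta_{q,j}\geq 1$. We obtain
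$$e_i\geq\sum_q\frac{b_q}{\beta_{q,i+1}\cdots\beta_{q,c}}.$$

Recall that $\sum_qb_q=e_c$, and consider the averages $\beta_j=\frac{1}{e_c}\sum_qb_q\beta_{q,j}$. The reciprocal of a product of positive variables is a convex function, hence the last inequality implies $e_i\geq e_c/(\beta_{i+1}\cdots\beta_c)$. In other words, we have
$$\sum_{j=i+1}^c\log(\beta_j/d_j)\geq 0\quad\text{for}\quad 0\leq i\leq c-1.$$
Using $y-1\geq\log y$ and summation by parts, with $d_0=0$, we deduce
$$\sum_{j=1}^c(\beta_j-d_j)\geq\sum_{j=1}^cd_j\log(\beta_j/d_j)=\sum_{i=0}^{c-1}(d_{i+1}-d_i)\sum_{j=i+1}^c\log(\beta_j/d_j)\geq 0.$$
Since $\sum_j\beta_j=c+\frac{1}{e_c}\sum_q\gamma_q$, this proves the proposition.
\end{proof}

\section{The bounds in terms of multiplicities}\label{sec_main}

In this section we combine the previous results in order to prove Theorems~\ref{thm_main} and~\ref{thm_mult}. We may assume that $X$ is affine.

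The local degrees make sense for every ideal $\fa$ that vanishes at $P$ and whose zero locus has codimension at least $r$ at $P$. Let $g_1,\ldots,g_r$ be general linear combinations of generators of $\fa$, and let $h_1,\ldots,h_n$ be general linear combinations of generators of the ideal of $P$. For $0\leq i\leq r$, the multiplicity of $\cO_{X,P}/(g_1,\ldots,g_i)$ is
$$e_i=\dim_{\CC}\cO_{X,P}/(g_1,\ldots,g_i,h_1,\ldots,h_{n-i}).$$
Therefore $e_0,\ldots,e_r$ are the mixed multiplicities of the images of $\fa$ and $\fm_P$ in the $r$-dimensional regular local ring $\cO_{X,P}/(h_1,\ldots,h_{n-r})$. By the inequalities of Teissier \cite{Tei} and Rees-Sharp \cite{RS}, we have $e_i^2\leq e_{i-1}e_{i+1}$. The quotients $d_i=e_i/e_{i-1}$ thus satisfy
$$\ord_P(\fa)=d_1\leq d_2\leq\ldots\leq d_r.$$

\begin{prop}\label{prop_divisors}
For every $i$, with $1\leq i\leq r$, there is a finite family $(E_q)_q$ of not necessarily distinct prime divisors over $X$, with center $P$, for which the integers $a_q=\ord_{E_q}(\fa)$, $b_q=\ord_{E_q}(\fm_P)$, and $k_q=k_{E_q}$ have the following properties:
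\begin{enumerate}
\item[i)] We have $\sum_qa_q=e_i$ and $\sum_qb_q=e_{i-1}$.
\item[ii)] We have $\sum_qk_q\leq ie_i+(n-1-d_1-\ldots-d_i)e_{i-1}$.
\item[iii)] If $i=r$ and $\fa$ defines a local complete intersection $Z$ of codimension $r$ that is singular at $P$, then $\me_P(Z)\leq (k_q+1)/a_q$ for every $q$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\pi\colon\widetilde{X}\to X$ be a log resolution of the product of $\fa$ and the ideal of $P$, which is an isomorphism away from the zero locus of $\fa$. Let $F$ and $M$ be the divisors defined by the inverse images of these two ideals. We can write
$$\pi^*\dv(g_j)=F+D_j\quad\text{and}\quad\pi^*\dv(h_j)=M+H_j,$$
where the $D_j$ and the $H_j$ are general members of base-point free linear systems. By Bertini's theorem, they are smooth and have simple normal crossings with each other and with the support of $F$. In particular,
$$\widetilde{C}=D_1\cap\ldots\cap D_{i-1}\cap H_1\cap\ldots\cap H_{n-i}$$
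is a smooth curve. It meets the support of $F$ transversely, at points that lie on a single component of $F$ and neither on $D_i$ nor on $H_{n-i+1}$.

Let $C$ be the subscheme of $X$ defined by $g_1,\ldots,g_{i-1},h_1,\ldots,h_{n-i}$. Around $P$, it meets the zero locus of $\fa$ only at $P$, since this locus has dimension at most $n-i$. It follows that in a neighborhood of $P$, the scheme $C$ is a complete intersection curve that is smooth away from $P$. It is therefore reduced, and $\widetilde{C}$ is its normalization.

We let $q$ run over the points of $\widetilde{C}$ lying over $P$, and take $E_q$ to be the component of $F$ through $q$. Since $\pi^{-1}(P)$ is the support of $M$, which is contained in that of $F$, the center of $E_q$ is $P$. On $\widetilde{C}$, the functions $g_i$ and $h_{n-i+1}$ vanish at $q$ to order $a_q$ and $b_q$, respectively. Their colengths in $\cO_{C,P}$ are $e_i$ and $e_{i-1}$, which gives i).

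Let $\omega$ be a generator of $\omega_{X,P}$. By computing on $\widetilde{X}$ the residue of $\omega/(g_1\cdots g_{i-1}h_1\cdots h_{n-i})$, we see that with the notation in Section~\ref{sec_curve}, we have
$$-\gamma_q=k_q-(i-1)a_q-(n-i)b_q.$$
We apply Proposition~\ref{prop_curve} to $g_1,\ldots,g_{i-1}$, on the smooth $i$-dimensional germ defined by $h_1,\ldots,h_{n-i}$ (when $i=1$, the curve is smooth and both sides of the inequality are $0$). The multiplicities that appear are $e_0,\ldots,e_{i-1}$, hence
$$\sum_qk_q\leq (i-1)e_i+(n-i)e_{i-1}-e_{i-1}\sum_{j=1}^{i-1}(d_j-1).$$
Since $e_i=d_ie_{i-1}$, this is the inequality in ii).

For iii), we take the $g_j$ to be combinations of $r$ generators of $\fa$, and we show that Theorem~\ref{thm_val} applies to $E_q$, with $p=r-1$ and the functions
$$g_1,\ldots,g_{r-1},h_1,\ldots,h_{n-r+1}.$$
The $g_j$ have order $a_q$ along $E_q$ and the $h_j$ have order $b_q$. Since $Z$ is singular at $P$, some nontrivial linear combination $f$ of the $r$ generators lies in $\fm_P^2$. The $g_j$ being general, $g_1,\ldots,g_{r-1},f$ generate $\fa$, hence
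$$a_q=\ord_q(f\vert_{\widetilde{C}})\geq 2b_q>b_q.$$

It remains to check the algebraic independence. The restrictions $y_j$ of $g_j/g_r$, for $j\leq r-1$, and $z_j$ of $h_j/h_{n-r+1}$, for $j\leq n-r$, form a regular system of parameters on $E_q$ at $q$. If we use an equation of $E_q$ at $q$ to define the initial forms, then those of our $n$ functions are
$$Uy_j\tau^{a_q}\quad(1\leq j\leq r-1),\qquad U'z_j\tau^{b_q}\quad(1\leq j\leq n-r),\qquad\text{and}\qquad U'\tau^{b_q},$$
where $U$ and $U'$ are units at $q$. Their differentials at $(q,1)\in E_q\times\CC^*$ are linearly independent, hence they are algebraically independent.
\end{proof}

We are now ready to prove the main results.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Put $\alpha_i=i+(n-d_1-\ldots-d_i)/d_i$. We apply Proposition~\ref{prop_divisors} to $\cI_Z$. Since $b_q\geq 1$ for all $q$, assertions i) and ii) give
$$\sum_q(k_q+1)\leq ie_i+(n-d_1-\ldots-d_i)e_{i-1}=\alpha_i\cdot\sum_qa_q.$$
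For every $i$, there is thus $q$ such that
\begin{equation}\label{eq_one_divisor}
\frac{k_q+1}{a_q}\leq\alpha_i.
\end{equation}
It follows that $\lct_P(X,Z)\leq\alpha_i$ for all $i$. Moreover, by iii), we have $\me_P(Z)\leq\alpha_r$.

We now prove that $\me_P(Z)\leq\alpha_i$ by descending induction on $i$. Let $i<r$. If $d_1+\ldots+d_i>n$, then $\alpha_i<r$, and (\ref{eq_lct}) gives $\me_P(Z)=\lct_P(X,Z)\leq\alpha_i$. Otherwise, as in \cite[Lemma~2.2]{CDM1}, we have
$$\alpha_i-\alpha_{i+1}=(n-d_1-\ldots-d_i)\Big(\frac{1}{d_i}-\frac{1}{d_{i+1}}\Big)\geq 0,$$
and we are done by the inductive hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_mult}]
Put $\alpha=\me_P(Z)$ and $e=\mult_P(Z)=d_1\cdots d_r$. For the equality cases, we use a classical fact: $e$ is at least the product of the orders at $P$ of any $r$ generators of $\cI_Z$, and if equality holds, then their lowest degree forms are a regular sequence that defines the tangent cone.

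The term $i=r$ in Theorem~\ref{thm_main} gives
\begin{equation}\label{eq_last}
d_1+\ldots+d_r+(\alpha-r)d_r\leq n.
\end{equation}
We have $d_1+\ldots+d_r\geq re^{1/r}$ and $d_r\geq e^{1/r}$. If $\alpha\geq r$, we deduce that $\alpha e^{1/r}\leq n$. Equality forces all $d_j$ to be equal to $d_1=\ord_P(\cI_Z)$, hence $e=\ord_P(\cI_Z)^r$. This proves i).

If $Z$ is $k$-Du Bois at $P$, then $\alpha\geq r+k$, and (\ref{eq_last}) gives the first inequality in ii). Suppose next that $Z$ is $k$-rational at $P$, so that $\alpha>r+k$. For the divisors in Proposition~\ref{prop_divisors}, with $i=r$, we get $k_q+1>(r+k)a_q$. Both sides are integers, hence $k_q\geq (r+k)a_q$. Summing over $q$ gives
$$(r+k)e_r\leq re_r+(n-1-d_1-\ldots-d_r)e_{r-1},$$
which is the first inequality in iii).

Let $p<r$ be the dimension of the image of $\cI_Z$ in $\fm_P/\fm_P^2$. The subscheme defined by $g_1,\ldots,g_j$ is smooth at $P$ if and only if $j\leq p$, hence
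$$d_1=\ldots=d_p=1\quad\text{and}\quad 2\leq d_{p+1}\leq\ldots\leq d_r.$$
It follows that $\sum_j(d_j-1)$ is at most $m-2k$ in ii) and at most $m-2k-1$ in iii). Since $d\leq 2^{d-1}$ when $d=1$ or $d\geq 2$, we have
$$e=d_1\cdots d_r\leq 2^{\sum_j(d_j-1)},$$
and we obtain the two bounds for the multiplicity.

If one of these bounds is attained, then $d_j=2$ for all $j>p$, and $e=2^{r-p}$. We can generate $\cI_Z$ at $P$ by $p$ elements with independent linear parts and $r-p$ elements of $\fm_P^2$. By the fact recalled above, the tangent cone is defined by a regular sequence consisting of $p$ linear forms and $r-p$ quadrics.
\end{proof}

\begin{rmk}
The inequality (\ref{eq_one_divisor}) does not use the complete intersection hypothesis. In particular, for every $\fm_P$-primary ideal $\fa$ we have
$$\sum_{i=1}^n\frac{1}{d_i}\leq\lct_P(\fa)\leq\min_{1\leq i\leq n}\Big\{i+\frac{n-d_1-\ldots-d_i}{d_i}\Big\},$$
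where the first inequality is the theorem of Demailly and Ph\d{a}m \cite{DP}. For integers $2\leq d_1\leq\ldots\leq d_n$, the lower bound is attained by $(x_1^{d_1},\ldots,x_n^{d_n})$, and by (\ref{eq_cone}), the upper bound is attained by general forms of these degrees.
\end{rmk}

\begin{rmk}
Proposition~\ref{prop_divisors} also gives a bound in terms of the log canonical threshold of the maximal ideal, of the kind studied in \cite{Shi}. Suppose that $Z$ is a normal, log canonical local complete intersection of dimension $m$, and let $\theta$ be the log canonical threshold of $\fm_P\cdot\cO_Z$ on $Z$. By inversion of adjunction \cite{EM}, the pair $(X,\cI_Z^r\cdot\fm_P^{\theta})$ is log canonical at $P$. Therefore $k_q+1\geq ra_q+\theta b_q$, and thus $k_q\geq ra_q+(\lceil\theta\rceil-1)b_q$. Summing over $q$, with $i=r$, we get $d_1+\ldots+d_r\leq n-\lceil\theta\rceil$. As in the last proof, this implies
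$$\mult_P(Z)\leq 2^{m-\lceil\theta\rceil}.$$
\end{rmk}

\begin{thebibliography}{CDMO}

\bibitem[CDM1]{CDM1} Q.~Chen, B.~Dirks, and M.~Musta\c{t}\u{a}, \emph{The minimal exponent of cones over smooth complete intersection projective varieties}, arXiv:2404.18289.

\bibitem[CDM2]{CDM2} Q.~Chen, B.~Dirks, and M.~Musta\c{t}\u{a}, \emph{The minimal exponent and $k$-rationality for local complete intersections}, J. \'{E}c. polytech. Math. \textbf{11} (2024); arXiv:2212.01898.

\bibitem[CDMO]{CDMO} Q.~Chen, B.~Dirks, M.~Musta\c{t}\u{a}, and S.~Olano, \emph{$V$-filtrations and minimal exponents for local complete intersections}, J. Reine Angew. Math. \textbf{811} (2024); arXiv:2208.03277.

\bibitem[dFEM]{dFEM} T.~de Fernex, L.~Ein, and M.~Musta\c{t}\u{a}, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004), 603--615.

\bibitem[DP]{DP} J.-P.~Demailly and H.~H.~Ph\d{a}m, \emph{A sharp lower bound for the log canonical threshold}, Acta Math. \textbf{212} (2014), 1--9.

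\bibitem[EM]{EM} L.~Ein and M.~Musta\c{t}\u{a}, \emph{Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. \textbf{126} (2004), 1355--1365.

\bibitem[Hel]{Hel} S.~Helmke, \emph{On Fujita's conjecture}, Duke Math. J. \textbf{88} (1997), 201--216.

\bibitem[HW]{HW} C.~Huneke and K.-i.~Watanabe, \emph{Upper bound of multiplicity of $F$-rational rings and $F$-pure rings}, Proc. Amer. Math. Soc. \textbf{143} (2015), 5021--5026.

\bibitem[Kol]{Kol} J.~Koll\'{a}r, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics, vol.~200, Cambridge University Press, 2013.

\bibitem[Lee]{Lee} J.~Lee, \emph{The minimal exponents of semi-quasihomogeneous and Khovanskii non-degenerate complete intersections}, arXiv:2608.14892.

\bibitem[Loe]{Loe} F.~Loeser, \emph{Fonctions d'Igusa $p$-adiques et polyn\^{o}mes de Bernstein}, Amer. J. Math. \textbf{110} (1988), 1--21.

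\bibitem[Mus]{Mus} M.~Musta\c{t}\u{a}, \emph{On some invariants of hypersurface singularities}, arXiv:2603.15579.

\bibitem[MP1]{MP1} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals for ${\mathbf Q}$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma \textbf{8} (2020), e19.

\bibitem[MP2]{MP2} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge filtration on local cohomology, Du Bois complex and local cohomological dimension}, Forum Math. Pi \textbf{10} (2022), e22.

\bibitem[RS]{RS} D.~Rees and R.~Y.~Sharp, \emph{On a theorem of B.~Teissier on multiplicities of ideals in local rings}, J. London Math. Soc. (2) \textbf{18} (1978), 449--463.

\bibitem[Sai]{Sai} M.~Saito, \emph{On $b$-function, spectrum and rational singularity}, Math. Ann. \textbf{295} (1993), 51--74.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Algebraic groups and class fields}, Graduate Texts in Mathematics, vol.~117, Springer, 1988.

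\bibitem[Shi]{Shi} K.~Shibata, \emph{Multiplicity and invariants in birational geometry}, J. Algebra \textbf{476} (2017), 161--185.

\bibitem[Tei]{Tei} B.~Teissier, \emph{Sur une in\'{e}galit\'{e} \`{a} la Minkowski pour les multiplicit\'{e}s}, Ann. of Math. (2) \textbf{106} (1977), 38--44.

\bibitem[Wat]{Wat} K.-i.~Watanabe, \emph{Invariant subrings which are complete intersections, I. (Invariant subrings of finite abelian groups)}, Nagoya Math. J. \textbf{77} (1980), 89--98.

\end{thebibliography}

\end{document}
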